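\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\hO}{\widehat{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A Subquadratic Algorithm for Matroid Intersection\\ with Real Weights and Independence Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study maximum weight matroid intersection with arbitrary real weights in the independence oracle model. We give a randomized algorithm that finds an optimal solution using $n^{1+o(1)}\min\{r,n^{8/9}\}$ queries in expectation, where $n$ is the number of elements and $r$ is the smaller of the two ranks. The best previous bound that does not depend on the weights was $O(nr^2)$. No truly subquadratic bound was known even for polynomially bounded integer weights.
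\end{abstract}

\section{Introduction}

An instance of maximum weight matroid intersection consists of two matroids on a set $E$ of $n$ elements and a weight $w(e)$ for each element. The task is to find a heaviest set that is independent in both matroids, while making few queries to their independence oracles. Write $r\ge1$ for the smaller of the two ranks and, when the weights are integers, $W$ for the largest weight.

In the unweighted case, binary search gives $\tO(nr)$ queries \cite{clssw,nguyen}. The quadratic barrier was broken in \cite{bbmn}, and the best bound is $\tO(nr^{3/4})$ \cite{blikstad}. The weighted case has lagged behind. The classical scaling algorithms \cite{fz,si} use $\tO(nr^{3/2}\log W)$ queries, and the cutting plane method \cite{lsw} uses $\tO(n^2\log W)$. Ene and Nguyen \cite{en} recently obtained $\tO(nr\log W)$. The reduction of \cite{hkk} transfers the unweighted bounds, but it loses a factor of $W$. All of these bounds are at least quadratic when $r$ and $W$ are of order $n$. Among bounds that do not depend on the weights, the record is still $O(nr^2)$, from the 1980s \cite{frank,bcg}. With the stronger rank oracle, $\tO(nr^{3/4}\log W)$ queries suffice \cite{tu}, but this bound also grows with the weights.

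In this work, we break the quadratic barrier in the independence oracle model, and we do so for all real weights. Table~\ref{tab:bounds} compares the bounds.

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Weights & Independence queries & Guarantee & Reference\\
\hline\hline
Unit & $\tO(nr^{3/4})$ & Randomized & \cite{blikstad}\\ \hline
Integer & $\tO(nr^{3/4}W)$ & Randomized & \cite{hkk}+\cite{blikstad}\\ \hline
Integer & $\tO(n^2\log W)$ & Randomized & \cite{lsw}\\ \hline
Integer & $\tO(nr\log W)$ & Randomized & \cite{en}\\ \hline
Real & $O(nr^2)$ & Deterministic & \cite{frank,bcg}\\ \hline
Real & $n^{1+o(1)}\min\{r,n^{8/9}\}$ & Randomized & \textbf{This work}\\ \hline
\end{tabular}
\caption{Query bounds for solving matroid intersection exactly.}\label{tab:bounds}
\end{table}

\begin{thm}\label{thm:main}
For every fixed $\kappa>0$, there is a randomized algorithm that always returns a maximum-weight common independent set, for arbitrary real weights. In expectation, it uses
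\[
O\bigl(n^{1+\kappa}\min\{r,n^{8/9}\}\bigr)
\]
independence queries and $n^{O(1)}$ arithmetic operations.
\end{thm}

\subsection{Algorithm overview}

As in \cite{fz,si,tu}, we work with a splitting of the weights and one optimal basis in each matroid. A shortest path in the exchange graph brings the two bases one element closer. We make each such augmentation cheap, and then we avoid most augmentations.

\textbf{One augmentation.} An independence oracle can quickly search the exchanges of an element outside a basis, but not those of an element inside it. Dijkstra's algorithm needs both. The oracle can, however, relax all arcs from a set $A$ to a set $A'$ using $\tO(|A|+|A'|)$ queries, and this suffices for acyclic graphs. For general graphs, we first obtain approximate distances by adapting the DAG projections of Haeupler, Jiang and Saranurak \cite{hjs}. For exact real distances, we find the length scale at which a giant strongly connected component first appears. Above this scale the component can be contracted, and below it the graph has a balanced directed cut. Recursing on both gives $n^{1+o(1)}$ queries per augmentation (Section~\ref{sec:paths}).

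\textbf{Fewer augmentations.} Together with an auction, these augmentations perform one scaling phase in $n^{5/3+o(1)}$ queries. Real weights can have $\Omega(n)$ relevant scales, so we must pass many scales at once. Following Tardos \cite{tardos}, we use large gaps in approximately optimal prices to restrict the instance to a face, in which each matroid is a direct sum. We then rewrite the weights so that few are large, and we keep only the $j$ largest. Passing all of their scales refines the direct sums substantially, so this happens only $\tO(n/j)$ times.

Solving the instance with $j$ weighted elements by augmentations would cost about $jn$ queries, and hence $n^2$ in total. We instead let the prices change only on a set of $O(jL)$ elements, chosen in the spirit of expander pruning \cite{sw}. This costs about $j^2L$ queries, but the resulting prices can be wrong. The key point is that they can be wrong in only one way. If the two bases are forced to differ in $v$ elements, then there is a tight cut with at least $vL-j$ elements on each side. We split the instance along this cut, solve both sides, and repair the error with $O(v)$ augmentations. Charging the smaller side bounds the total number of repairs by $\tO(n/L)$. The choice $j\approx n^{7/9}$ and $L\approx n^{1/9}$ balances the costs.

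\section{Preliminaries}

\subsection{Matroid definitions and facts}

For a vector $x$ on $E$, let $x(S)=\sum_{e\in S}x(e)$ and $\|x\|=\max_e|x(e)|$. The \emph{upper sets} of $x$ are the sets $\{e:x(e)\ge t\}$. A basis is \emph{$x$-maximum} if it maximizes $x(B)$. The Greedy algorithm finds one with one query per element. We use the following standard facts; see \cite{schrijver}.

\begin{itemize}
\item[(F1)] A basis $B$ is $x$-maximum if and only if $|B\cap S|=\rk(S)$ for every upper set $S$ of $x$. Equivalently, $x(u)\ge x(e)$ whenever $B-u+e$ is a basis.
\item[(F2)] Fix an order for breaking ties. If one price $x(e)$ changes, the greedy basis changes by at most one exchange. In this exchange, $e$ enters if its price rose and leaves if its price fell.
\item[(F3)] The $x$-maximum bases of $M$ are the bases of the matroid $M^x=\bigoplus_t (M|\{x\ge t\})/\{x>t\}$. If every upper set of $x$ is an upper set of $y$, then by (F1) the matroids $M$ and $M^x$ have the same $y$-maximum bases.
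\item[(F4)] Let $u_1,\dots,u_k\in B$ and $e_1,\dots,e_k\notin B$ be distinct. Suppose that every $B-u_a+e_a$ is a basis, and no $B-u_a+e_b$ with $a<b$ is a basis. Then performing all $k$ exchanges gives a basis.
\end{itemize}

\subsection{Reduction to finding a common basis}\label{sec:pad}

We use the usual padding, as in \cite{tu,en}. Add $r$ free dummy elements of weight zero to both matroids, and truncate both to rank $r$. The dummy elements form a common basis. Removing the dummies from a maximum-weight common basis solves the original problem. From now on, $n$ denotes the size of the padded ground set, and $m$ denotes the size of the subproblem under discussion.

Every matroid below is built from the input by taking minors, taking direct sums, and padding. Every test asks whether $I+e$ is independent for a set $I$ already known to be independent. In a direct sum, this concerns only the summand containing $e$. We store a basis of each contracted set, which for $M^x$ takes one greedy run. Thus each test costs at most one query to the input.

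\textbf{Notation.} Fix a small $\kappa>0$ and assume that $n$ is large in terms of $\kappa$. The notation $\tO$ hides powers of $\log n$, and $\hO$ hides a factor $n^{O(\kappa)}$. Randomized subroutines succeed with probability $1-n^{-C}$ for any desired constant $C$. We assume that they all succeed until Section~\ref{sec:analysis}.

\subsection{Weight splitting for pairs of bases}

Let $M_1,M_2$ have the same ground set and the same rank. A \emph{pair} $(B_1,B_2)$ consists of a basis of each. Its \emph{difference} is $g=\ind_{B_1}-\ind_{B_2}$, and its \emph{deficit} is $|B_1\setminus B_2|$. A price vector $p$ \emph{certifies} the pair for the weights $w$ if $B_1$ is $p$-maximum and $B_2$ is $(w-p)$-maximum. A certified pair of deficit zero is a maximum-weight common basis \cite{frank}. Let
\[
F_w(p)=\max_{B\text{ basis of }M_1}p(B)+\max_{B\text{ basis of }M_2}(w-p)(B).
\]
For any pair and any $p$, we have
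\begin{equation}\label{eq:dual}
F_w(p)-\langle g,p\rangle\ge w(B_2),\quad\text{with equality if and only if $p$ certifies the pair.}
\end{equation}

\begin{lem}[Monotonicity]\label{lem:mono}
Let $\|w-w'\|\le\eta$ and $\mu\ge0$. Suppose that $(y-x)(u)\ge(y-x)(v)+2\eta$ for all $u\in S$ and $v\notin S$. Then
\[
F_{w'}(x+\mu\ind_S)-F_{w'}(x)\le F_w(y+\mu\ind_S)-F_w(y).
\]
\end{lem}
\begin{proof}
The right side is the integral over $t\in[0,\mu]$ of $|B_1\cap S|-|B_2\cap S|$, where $B_1,B_2$ are the greedy bases for $y+t\ind_S$ and $w-y-t\ind_S$. The left side has the same form. Up to an additive constant, $y$ arises from $x$ by raising prices in $S$ and lowering prices outside $S$. Up to an additive constant, $w-y$ arises from $w'-x$ by doing the opposite. By (F2), none of these changes decreases $|B_1\cap S|$ or increases $|B_2\cap S|$.
\end{proof}

\section{The main algorithm}\label{sec:main}

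\subsection{Subroutine guarantees}

Let $j=\lceil n^{7/9}\rceil$ and $L=\lceil n^{1/9}\rceil$. The following propositions concern two matroids of equal rank on a set $E$ of $m$ elements. We prove them in Sections~\ref{sec:graph}--\ref{sec:sparse}.

\begin{prop}[Augmentation]\label{prop:aug}
Suppose we are given a certified pair with difference $g$, and a vector $b$ that is the difference of some pair. We can compute a pair with difference $b$, and prices certifying it, using $\hO(m\|g-b\|_1)$ queries.
\end{prop}

\begin{prop}[Scaling]\label{prop:scale}
Suppose we are given $y_1,y_2$ with $\|w-y_1-y_2\|\le\eta$, and a common basis that is $y_i$-maximum in $M_i$ for $i=1,2$. We can compute the same objects for $\eta/2$ using $\hO(m^{5/3})$ queries.
\end{prop}

\begin{prop}[Minimum deficit]\label{prop:deficit}
Using $\hO(m^{5/3})$ queries, we can find a pair $(B_1,B_2)$ and a set $R$ with the following properties. The set $R$ contains $B_1\setminus B_2$ and avoids $B_2\setminus B_1$. Among the bases of their matroids, $B_1$ minimizes $|B\cap R|$ and $B_2$ maximizes $|B\cap R|$.
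\end{prop}

\begin{prop}[Few weighted elements]\label{prop:sparse}
Suppose we are given a common basis, and weights supported on at most $j$ elements. Using $\hO(m+j^2L+m^3L^2/j^2)$ queries, we can find prices $q$ such that, for every $S\subseteq E$, some pair certified by $q$ has a difference $g$ with
\[
g(S)\le\frac{\min\{|S|,|E\setminus S|\}+j}{L}.
\]
\end{prop}

\subsection{Faces and equivalent weights}

Given $x$ and $\theta>0$, sort the elements by $x$ and cut the list wherever consecutive values differ by at least $\theta$. The pieces are the \emph{$\theta$-groups} of $x$. Let $[x]_\theta$ assign to each element the least value in its group, so that $\|x-[x]_\theta\|\le n\theta$. Define the \emph{face}
\[
\Phi_\theta(x_1,x_2)=\bigl(M_1^{[x_1]_\theta},M_2^{[x_2]_\theta}\bigr).
\]
Its set of pairs grows with $\theta$, and it contains every pair in which each $B_i$ is $x_i$-maximum. The next lemma is a proximity statement in the style of \cite{tardos}.

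\begin{lem}[Lifting a certificate]\label{lem:lift}
Let $\eta>0$, $\|w-y_1-y_2\|\le\eta$, and $\|x_i-y_i\|\le\eta$ for $i=1,2$. Suppose that some pair in which each $B_i$ is $y_i$-maximum has difference $b$. Let $p$ certify a pair with difference $b$ for $w$ in the face $\Phi_{10n\eta}(x_1,x_2)$. Without any queries, we can find prices that certify this last pair in $(M_1,M_2)$.
\end{lem}
\begin{proof}
By (F3), any vector within distance $2n\eta$ of $x_i$ has the same maximum bases in $M_i$ as in the face. This applies in particular to $y_i$. Let $G(z)=F_w(z)-\langle b,z\rangle$ and $G'(z)=F_{y_1+y_2}(z)-\langle b,z\rangle$, both evaluated in the face. By \eqref{eq:dual}, $p$ minimizes $G$ and $y_1$ minimizes $G'$.

Suppose that two consecutive values of $p-y_1$ differ by $2\eta+\mu$ with $\mu>0$. Let $S$ be the set of elements above this gap. Lemma~\ref{lem:mono} gives
\[
0\le G'(y_1+\mu\ind_S)-G'(y_1)\le G(p)-G(p-\mu\ind_S).
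\]
By \eqref{eq:dual}, $p-\mu\ind_S$ also certifies the pair in the face. Shrink all such gaps in this way, and add a constant to $p$ so that it agrees with $y_1$ somewhere. Now $\|p-y_1\|\le2(n-1)\eta$. Hence $\|p-x_1\|\le2n\eta$ and $\|w-p-x_2\|\le2n\eta$, and $p$ certifies the pair in $(M_1,M_2)$.
\end{proof}

Each subproblem comes with partitions $\cP_1,\cP_2$ of its ground set into \emph{classes}, such that $M_i$ is the direct sum of its restrictions to the classes of $\cP_i$. Two weight vectors are \emph{equivalent} if they differ by $\alpha_1+\alpha_2$, where $\alpha_i$ is constant on each class of $\cP_i$. All bases of $M_i$ have the same $\alpha_i$-weight. Thus adding $\alpha_1$ converts a certificate for one vector into a certificate for the other.

We use the following result of Andersen and Feige \cite[Sections 4 and 5]{af}, which builds on \cite{racke}. For a connected graph of size $O(n)$, one can compute in polynomial time a distribution on polynomially many spanning trees such that each edge lies on $O(\log^2n)$ fundamental cycles in expectation. Subdividing the edges extends this to multigraphs, and we apply it to each component.

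\begin{lem}[Rewriting the weights]\label{lem:rewrite}
Let $m>j$. Without any queries, we can find $c$ equivalent to $w$ with the following property. Let $\Delta$ be the $(j+1)$st largest value of $|c(e)|$. If $c'$ is equivalent to $w$ and $|c'(e)|<\Delta/n$ for all $e$ outside a set $Y$, then $|Y|=\Omega(j/\log^2n)$.
\end{lem}
\begin{proof}
Form the bipartite multigraph on $\cP_1\sqcup\cP_2$ in which each element joins its two classes. For every spanning forest $H$, there is an equivalent vector $c_H$ that vanishes on $H$. Alternating sums around cycles are the same for all equivalent vectors, so $c_H(e)$ is the alternating sum of $c'$ around the fundamental cycle of $e$. Among the forests in the support of the distribution, choose the one that minimizes the $(j+1)$st largest value of $|c_H|$, and let $c=c_H$.

For some forest $H'$ in the support, only $O(|Y|\log^2n)$ fundamental cycles meet $Y$. If $\Delta>0$, every element whose cycle is not one of these has $|c_{H'}(e)|<\Delta$. By the choice of $H$, more than $j$ cycles must meet $Y$. If $\Delta=0$, then $Y=E$.
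\end{proof}

\subsection{The recursion}

The procedure \textsc{Solve} receives two matroids with a known common basis, weights $w$, and partitions $\cP_1,\cP_2$. It returns a common basis together with certifying prices. In the first call, each partition has a single class.

\begin{enumerate}
\item If $m\le j$, let $c=w$ and $\Delta=0$. Otherwise, obtain $c$ and $\Delta$ from Lemma~\ref{lem:rewrite}. It suffices to solve the problem for $c$.

\item If $\Delta=0$, then $c$ has at most $j$ nonzero entries. Let $B_1$ be the common basis, and let $B_2$ be the greedy basis for $c$, with ties favoring $B_1$. The prices $p=0$ certify this pair, and its deficit is at most $j$ by (F2). Apply Proposition~\ref{prop:aug} with $b=0$ and return.

\item Let $\bar c$ keep the $j$ entries of $c$ of largest absolute value and be zero elsewhere, so that $\|c-\bar c\|\le\Delta$. Apply Proposition~\ref{prop:sparse} to $\bar c$, and let $q_1=q$ and $q_2=\bar c-q$.

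\item For $t=0,1,\dots$, let $\theta_t=(30n^2)^t\Delta$ and $\Phi^t=\Phi_{\theta_t}(q_1,q_2)$. Apply Proposition~\ref{prop:deficit} to $\Phi^t$, obtaining a pair with difference $g_t$ and deficit $v_t$, and a set $R_t$. Stop at the first $t\ge1$ with $v_{t-1}\le2v_t$.

\item Let $\pi=2g_t-\ind_{R_t}$. If $\Phi^t=(N_1,N_2)$, let $\Psi=(N_1^{\pi},N_2^{-\pi})$. Let $Z$ be the support of $g_t$, and let $E_1=R_t\setminus Z$ and $E_2=E\setminus(R_t\cup Z)$.

\item Let $\eta=\Delta/(30n^3)$. For each nonempty $E_a$, do the following in the restriction $\Psi|E_a$.
\begin{enumerate}
\item Starting from $y_i=[q_i]_{\theta_t}$, apply Proposition~\ref{prop:scale} until $\|c-y_1-y_2\|\le\eta$.
\item Call \textsc{Solve} on the face $\Phi_{10n\eta}(y_1,y_2)$ with weights $c$. Its classes for the $i$th matroid are the nonempty intersections of the classes of $\cP_i$ with the $10n\eta$-groups of $y_i$.
\item Lift the returned certificate to $\Psi|E_a$ by Lemma~\ref{lem:lift}, with $x_i=y_i$ and $b=0$.
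\end{enumerate}

\item Combine the results into a pair with difference $g_t$ that is certified in $\Phi^t$. Apply Proposition~\ref{prop:aug} in $\Phi^t$ to change the difference to $g_{t-1}$. Lift the certificate to $(M_1,M_2)$. Apply Proposition~\ref{prop:aug} with $b=0$ and return.
\end{enumerate}

\begin{lem}[Correctness of one call]\label{lem:correct}
If the recursive calls are correct, then all steps can be carried out and the output is correct. Step 4 stops with $t=O(\log n)$, and step 6(a) uses $O(\log^2n)$ scaling phases.
\end{lem}
\begin{proof}
The deficits $v_t$ are nonnegative integers that more than halve until step 4 stops. Hence $t=O(\log n)$.

Consider the pair $(B_1,B_2)$ with difference $g_t$. In $N_1$, the basis $B_1$ is maximum for both $g_t$ and $-\ind_{R_t}$. In $N_2$, the basis $B_2$ is maximum for both of their negatives. So this is a pair of $\Psi$. The vector $\pi$ takes the values $1,-2,-1,0$ on the sets $B_1\setminus B_2$, $B_2\setminus B_1$, $E_1$, $E_2$, respectively. By (F3), both matroids of $\Psi$ are direct sums over these four sets. Each summand on the first two sets has a unique basis, and $B_1\cap E_a$ is a common basis of $\Psi|E_a$.

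All bases of $N_i$ have the same $[q_i]_{\theta_t}$-weight. Thus this common basis is a valid start for step 6(a). The initial error is at most $\Delta+2n\theta_t=n^{O(\log n)}\eta$, which bounds the number of phases. The final basis of step 6(a) is a common basis for the recursive call.

In step 7, take the certificates on $E_1$ and $E_2$, and give the elements of $Z$ price zero. These prices certify a pair with difference $g_t$ in $\Psi$. After adding a large multiple of $\pi$, they certify it in $\Phi^t$, by (F3). Every pair of $\Phi^{t-1}$ is a pair of $\Phi^t$, so the difference $g_{t-1}$ is attainable in $\Phi^t$. Finally, apply Lemma~\ref{lem:lift} with $x_i=q_i$, $y_i=[q_i]_{\theta_{t-1}}$, $b=g_{t-1}$, and error bound $3n\theta_{t-1}$. Its hypotheses hold because $\|c-y_1-y_2\|\le\Delta+2n\theta_{t-1}$ and $\theta_t=10n\cdot3n\theta_{t-1}$.
\end{proof}

We bound the number of calls, and thereby prove termination, in Section~\ref{sec:analysis}.

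\section{The exchange graph}\label{sec:graph}

Let $p$ certify $(B_1,B_2)$. As in \cite{fz,tu}, the \emph{exchange graph} has vertex set $E$ and the following arcs:
\begin{align*}
u\to e&\text{ of length }p(u)-p(e)&&\text{if $u\in B_1$, $e\notin B_1$, and $B_1-u+e$ is a basis of $M_1$},\\
e\to u&\text{ of length }(w-p)(u)-(w-p)(e)&&\text{if $u\in B_2$, $e\notin B_2$, and $B_2-u+e$ is a basis of $M_2$}.
\end{align*}
By (F1), a price vector certifies the pair exactly when all lengths are nonnegative. Applying (F1) to $-\ind_R$ and $\ind_R$ also shows that
\begin{equation}\label{eq:closed}
\text{if no arc leaves $R$, then $B_1$ minimizes $|B\cap R|$ and $B_2$ maximizes $|B\cap R|$.}
\end{equation}

\textbf{Access to the graph.} Call a graph \emph{accessible} if it arises from an exchange graph by any sequence of the following operations: taking an induced subgraph, deleting all arcs longer than a threshold, adding a nonnegative constant to all lengths, reversing all arcs, and adding explicitly known vertices and arcs of nonnegative length. Given labels $\lambda$, \emph{relaxing} from $A$ to $A'$ means replacing $\lambda(v)$, for each $v\in A'$, by the minimum of $\lambda(v)$ and all values $\lambda(u)+\ell(u,v)$ over arcs $u\to v$ with $u\in A$. Here $\ell$ denotes arc length.

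\begin{lem}[Batch relaxation]\label{lem:relax}
In an accessible graph, we can relax from $A$ to $A'$ using $\tO(|A|+|A'|)$ queries.
\end{lem}
\begin{proof}
Explicit arcs are free, and we treat the two matroids separately. Fix one, with basis $B$ and prices $x$. An arc between $u\in B$ and $e\notin B$ exists when $u$ lies in the fundamental circuit of $e$ and $x(u)-x(e)$ passes a known threshold test. Its length is $x(u)-x(e)$ plus a constant. The circuit meets a set $X\subseteq B$ exactly when $(B\setminus X)+e$ is independent. So binary search finds the first neighbor of $e$ in any list of elements of $B$, as in \cite{clssw,nguyen}.

If the arcs point from $B$ to its complement, each head $e$ searches the tails in increasing order of $\lambda(u)+x(u)$. Otherwise, process the tails $e$ in increasing order of $\lambda(e)-x(e)$. Each tail repeatedly finds a neighboring head that is still unclaimed, and claims it. Every head is then claimed by its best tail. There are at most $|A|+|A'|$ searches.
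\end{proof}

The next proposition is proved in Section~\ref{sec:paths}.

\begin{prop}[Exact distances]\label{prop:sssp}
Given an accessible graph on $m$ vertices and labels $\lambda(v)\in\mathbb{R}\cup\{\infty\}$, we can compute $d(v)=\min_u(\lambda(u)+\dist(u,v))$ for all $v$ using $\hO(m)$ queries. Within the same bound, we can find a path between two given vertices if one exists.
\end{prop}

\begin{lem}[Moving one unit]\label{lem:push}
Let $p$ certify a pair with difference $g$. Let $d$ be the distances from an element $u$ in the exchange graph, and let $d(v)\le D<\infty$. Using $\hO(m)$ queries, we can find a pair with difference $g-\ind_u+\ind_v$ that is certified by $p'=p-\max\{D-d,0\}$.
\end{lem}
\begin{proof}
The new prices add $\min\{d(a),D\}-\min\{d(b),D\}$ to the length of an arc $a\to b$. All lengths remain nonnegative, and a shortest $u$--$v$ path gets length zero. Find a simple $u$--$v$ path in the graph of zero-length arcs. Label its vertices by their positions and relax once. This finds, for each vertex other than $u$, its earliest in-neighbor on the path. Following these pointers back from $v$ gives a path that has no zero-length arc skipping forward.

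The zero-length arcs are exactly the exchanges in $M_1^{p'}$ and $M_2^{w-p'}$. By (F4), we can perform all exchanges of the path in these two matroids. An arc $a\to b$ changes the difference by $\ind_b-\ind_a$, and these changes telescope.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aug}]
If $g\ne b$, choose $u$ with $g(u)>b(u)$, and let $R$ be the set reachable from $u$. By \eqref{eq:closed}, we have $g(R)\le b(R)$. Hence some $v\in R$ has $g(v)<b(v)$. Lemma~\ref{lem:push} with $D=d(v)$ decreases $\|g-b\|_1$ by two.
\end{proof}

\section{Shortest paths with almost linearly many queries}\label{sec:paths}

To \emph{sweep} a sequence of vertex sets, recursively sweep its first half, relax from the first half to the second half, and recursively sweep the second half. When the sweep reaches a set, all arcs into it from earlier sets have been relaxed. By Lemma~\ref{lem:relax}, the number of queries is nearly linear in the total size of the sets. Throughout this section, $\eps=1/\log^3n$.

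\subsection{Approximate distances}

A \emph{shortcut} is an explicit arc that stands for a stored walk of the same length. Let $P$ be a sequence containing every vertex, with repetitions allowed. Let $d_P(u,v)$ be the least length of a $u$--$v$ walk, possibly using shortcuts, whose vertices form a subsequence of $P$. Sweeping $P$, with a separate label for each occurrence, computes $\min_u(\lambda(u)+d_P(u,v))$ for all $v$, and the corresponding walks, using $\tO(|P|)$ queries. We can also sweep backward in the reversed graph.

The next lemma constructs a form of the DAG projections of \cite{hjs} using only relaxations. Its splitting step uses the random order of centers from \cite{ckr,frt}.

\begin{lem}[A short sweeping order]\label{lem:plan}
Let $G$ be accessible, with $m$ vertices and lengths in $[1,n^{O(1)}]$. Using $\hO(m)$ queries, we can construct shortcuts and a sequence $P$ of length $\tO(m)$ such that $\dist\le d_P\le(1+\eps)\dist$.
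\end{lem}
\begin{proof}
Let $K=n^\kappa$ and $\delta=1/\log^5n$, and let $V$ be a list of the vertices. If $m\le K$, learn $G$ with $m$ relaxations, add all shortest paths as shortcuts, and take $P=VV$. Otherwise we recurse on induced subgraphs of size at most $m/K$, so the recursion has constant depth.

Start with $P=V$, and perform a round for each $\rho=1,2,4,\dots,n^{O(1)}$. Before the round, every $x$--$y$ path in $G$ of length $\ell<\rho$ satisfies $d_P(x,y)\le\alpha\ell$, for some $\alpha\le1+\eps$. The round extends this to lengths below $2\rho$, with a slightly larger $\alpha$. A path of length below $3\rho$ consists of at most three paths of length below $\rho$, joined by single arcs. So $Q=PPP$ has stretch $\alpha$ on such paths. We add new shortcuts only at the end of the round, which keeps $d_Q$ fixed. Let $s=\delta\rho$.

\emph{Hubs.} Call $u$ and $v$ \emph{close} if $d_Q(u,v)\le s$ and $d_Q(v,u)\le s$. Sample $O(K\log n)$ vertices as hubs. Compute $d_Q$ to and from every hub, and record these walks as shortcuts. Suppose that an $x$--$y$ path of length $\ell\in[\rho,2\rho)$ visits a vertex close to a hub $h$. Then $\dist(x,h)+\dist(h,y)\le\ell+2s<3\rho$. The two shortcuts through $h$ therefore have total length at most $\alpha(1+2\delta)\ell$. Let $V'$ be the set of vertices close to no hub. With high probability, each vertex of $V'$ is close to at most $m/(10K)$ vertices.

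\emph{Splitting.} Let $X\subseteq V'$ have more than $m/K$ vertices. At most $0.1|X|^2$ ordered pairs in $X$ are close, so at most $0.55|X|^2$ ordered pairs satisfy $d_Q(u,v)\le s$. Hence the ball $\{v\in X:d_Q(u,v)\le s\}$ has size at most $0.7|X|$ for at least $0.2|X|$ vertices $u\in X$. Estimate all ball sizes by sweeping backward from $O(\log n)$ random vertices of $X$. This gives at least $0.2|X|$ \emph{centers} whose balls have size at most $0.8|X|$.

Order the centers randomly, and let $d_k(v)$ be the minimum of $d_Q(u,v)$ over the first $k$ centers $u$. Choose $a$ uniformly among the multiples of $2\eps s$ in $[0,s-2\eps s]$. By binary search, find the least $k$ for which the second of the following sets has size at least $0.1|X|$:
\[
X_{\rm out}=\{v\in X:d_k(v)>a\},\qquad X_{\rm in}=\{v\in X:d_k(v)\le a+2\eps s\}.
\]
Then $|X_{\rm in}|\le0.9|X|$. For a fixed $v$, the prefix minima $d_1(v),d_2(v),\dots$ take $O(\log n)$ distinct values in expectation. So $v$ lies in both sets with probability $O(\eps\log n)$. After $O(\log n)$ trials, we have $|X_{\rm out}\cap X_{\rm in}|=O(\eps\log n)|X|$, and hence $|X_{\rm out}|\le0.95|X|$.

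Consider a path in $X$ of length at most $\eps s$. Once it visits a vertex with $d_k\le a$, all later vertices have $d_k\le(1+\eps)(a+\eps s)\le a+2\eps s$. Thus the path consists of a part in $X_{\rm out}$ followed by a part in $X_{\rm in}$, either of which may be empty.

\emph{The new sequence.} Start from the list $(V')$, and repeatedly replace a set $X$ of size more than $m/K$ by $X_{\rm out},X_{\rm in}$, in this order. The depth of splitting is $O(\log n)$, so the total size stays below $2m$ and there are $O(K\log n)$ splits. Every path in $V'$ of length at most $\eps s$ is a concatenation of subpaths lying in the final sets, in the order of the list. Recurse on the subgraphs induced by these sets, and concatenate the resulting sequences into $P'$.

A path of length below $2\rho$ consists of $O(1/(\eps\delta))$ paths of length at most $\eps s$, joined by single arcs. Append to $P$ that many copies of $P'$, followed by $VVV$. The copies of $P'$ serve the paths inside $V'$, and $VVV$ serves the routes through hubs.

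The new stretch is at most the larger of $\alpha(1+2\delta)$ and the stretch of the recursive calls. There are $O(\log n)$ rounds and constantly many levels, so the stretch never exceeds $(1+2\delta)^{O(\log n)}\le1+\eps$. Each level multiplies the length of the sequence and the total size of the subproblems by a power of $\log n$. Each round uses $\tO(K)$ sweeps. Hence $|P|=\tO(m)$, and the total cost is $\tO(mK)$.
\end{proof}

We use two consequences for an arbitrary accessible graph, each costing $\hO(m)$ queries.
\begin{itemize}
\item[(A)] We can find all vertices reachable from a given set, and a path to any of them. To do so, add a constant larger than all lengths to every length, rescale, and apply the lemma.
\item[(B)] Given labels and $D>0$, we can compute estimates $\hat d\ge d$ such that $\hat d(v)\le\lambda(u)+\ell+3\eps D$ for every $u$--$v$ path of length $\ell<D$. To do so, delete the arcs longer than $D$, add $\eps D/m$ to every length, rescale, and apply the lemma.
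\end{itemize}

\subsection{Exact distances}

\begin{proof}[Proof of Proposition~\ref{prop:sssp}]
The statement about paths is (A). We compute $d$ recursively, using the Bellman--Ford algorithm when $m$ is bounded by a constant. Let $\gamma>0$ be a small constant depending on $\kappa$. Call a strongly connected component \emph{giant} if it has more than $(1-\gamma)m$ vertices. We can find one, if it exists, by applying (A) in both directions from $O(\log n)$ random vertices. The possible arc lengths form a known list of polynomial size. By binary search, find the least $\Delta\ge0$ such that the arcs of length at most $\Delta$ form a giant component $C$. Let $\Delta=\infty$ if there is no such value.

\emph{A balanced cut below $\Delta$.} The graph of arcs shorter than $\Delta$ has no giant component. Its last components in a topological order therefore include at least $\gamma m/2$ vertices that each reach at most $(1-\gamma/2)m$ vertices. Search backward from $O(\log n)$ random vertices to estimate how many vertices each vertex reaches. This gives a list of at least $\gamma m/2$ vertices that each reach at most $(1-0.3\gamma)m$ vertices. Find the shortest prefix of the list that reaches at least $0.1\gamma m$ vertices. Let $Y$ be the set it reaches, and let $X$ be the complement. Both sets have size at most $(1-0.1\gamma)m$, and no arc shorter than $\Delta$ goes from $Y$ to $X$. If $\Delta=\infty$, recurse on $X$, relax from $X$ to $Y$, recurse on $Y$, and stop.

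\emph{Contraction above $\Delta$.} Contract $C$ to a vertex whose label is the least label in $C$. Two relaxations give the shortest arcs into and out of this vertex, so the contracted graph is accessible. It has at most $2\gamma m$ vertices. Recursing on it gives values $d'$ with
\[
d'\le d\le d'+m\Delta.
\]
If $\Delta=0$, we are done. Otherwise, discard the vertices with $d'=\infty$. The union of the intervals $[d'(v),d'(v)+2m\Delta)$ consists of disjoint half-open intervals of length at most $2m^2\Delta$. We know which one contains each $d(v)$. Sweep the corresponding vertex sets in increasing order, applying the following procedure to each.

\emph{Settling an interval.} Labels are always upper bounds on $d$, and a vertex is \emph{settled} once its label is known to be exact. The procedure receives an interval $[a,a+D)$ and a set $A$ of unsettled vertices that includes every vertex whose distance lies in the interval. All vertices with $d<a$ are already settled, and their arcs into $A$ have been relaxed. The procedure settles exactly the vertices whose distances lie in the interval. A shortest path to such a vertex ends with a subpath that lies in $A$, starts at an exact label, and has length less than $D$.

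If $D\le\Delta$, this subpath never goes from $Y$ to $X$. Run the full algorithm recursively on $A\cap X$, relax into $A\cap Y$, and run it recursively on $A\cap Y$. Settle the vertices whose labels are now below $a+D$.

If $D>\Delta$, apply (B) to the graph induced by $A$. This estimates every distance in the interval from above, with error at most $3\eps D$. Choose $z$ in the middle third of the interval so that only $O(\eps)|A|$ estimates lie in $[z,z+3\eps D)$. Settle $[a,z)$ using the set $\{\hat d<z+3\eps D\}$. Relax from the newly settled vertices into $A$. Then settle $[z,a+D)$ using the unsettled vertices of $\{\hat d\ge z\}$. Calls with an empty set are skipped.

\emph{Number of queries.} The intervals are split to depth $O(\log n)$. At each depth, the sets have total size at most $(1+O(\eps))^{O(\log n)}m=(1+o(1))m$, and the same bound holds for the sets at the leaves. Thus the cost $Q(m)$ satisfies
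\[
Q(m)\le Q(2\gamma m)+\sum_iQ(m_i)+\hO(m),\qquad m_i\le(1-0.1\gamma)m,\quad\sum_im_i\le(1+o(1))m.
\]
For sufficiently small $\gamma$, we have $(2\gamma)^{1+\kappa}+(1-0.1\gamma)^\kappa<1$. Induction then gives $Q(m)=\hO(m^{1+\kappa})=\hO(m)$.
\end{proof}

\section{Algorithm for one scaling phase}\label{sec:scale}

We combine the weight adjustment of \cite{si,tu} with the batch updates of \cite{bt}, and we finish with our augmentations.

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Let $B$ be the given basis, and let $k=m^{2/3}$. Maintain a counter $h(e)$ for each element, initially zero, and let
\[
z_1=y_1-\tfrac\eta2\lfloor h/2\rfloor,\qquad z_2=w-y_1+\tfrac\eta2\lceil h/2\rceil.
\]
We always have $\|w-z_1-z_2\|\le\eta/2$. In each round, compute the greedy bases $B_i$ for $z_i$, with a fixed order for breaking ties. If the deficit exceeds $k$, increase $h$ by one on $B_1\setminus B_2$ and repeat. Otherwise, apply Proposition~\ref{prop:aug} for the weights $z_1+z_2$ with $b=0$. This last step costs $\hO(mk)$ queries and gives the required output.

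Each increment either lowers $z_1(e)$ or raises $z_2(e)$, but not both. By (F2), an element can enter $B_2$ only if its $z_2$-price was raised, and then it stays in $B_1$. It can leave $B_1$ only if its $z_1$-price was lowered, and then it stays outside $B_2$. So no element ever joins $B_2\setminus B_1$, and $h$ vanishes on this set.

Since $B_i$ is $z_i$-maximum and $B$ is $y_i$-maximum, we have
\[
\lfloor h/2\rfloor(B_1)\le\lfloor h/2\rfloor(B),\qquad\lceil h/2\rceil(B_2)\ge\lceil h/2\rceil(B)-2m.
\]
It follows that $h(B_1\setminus B_2)=h(B_1)-h(B_2)\le6m$. Every round but the last therefore increments at least $k/2$ counters of value at most $12m/k$. There are $O(m^2/k^2)$ rounds, costing $O(m^{5/3})$ queries in total.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deficit}]
Give every element weight one, and pad as in Section~\ref{sec:pad}. Start from zero prices and apply Proposition~\ref{prop:scale} until the error is below $1/(4m)$. The resulting basis is within less than one of the optimum. So it yields a largest common independent set. Extend this set to bases $B_1,B_2$, which form a pair of minimum deficit. Let $R$ be the set reachable from $B_1\setminus B_2$ in the exchange graph for $w=p=0$. By Lemma~\ref{lem:push} and the minimality of the deficit, $R$ avoids $B_2\setminus B_1$. The remaining properties follow from \eqref{eq:closed}.
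\end{proof}

\section{Finding prices for few weighted elements}\label{sec:sparse}

In this section, we prove Proposition~\ref{prop:sparse}. Let $B$ be the common basis, and let $w$ be supported on $T$, where $|T|\le j$. We use the symmetry that interchanges $M_1$ with $M_2$ and $q$ with $w-q$. It negates the difference of a pair, and it negates the prices outside $T$.

\textbf{Where the prices may change.} Let
\[
f(S)=\rk_{M_1}(S)+\rk_{M_2}(E\setminus S)-|B|.
\]
This function is submodular, and $0\le f(S)\le|S|$. We find a set $U_+\supseteq T$ that minimizes $f(S)+|S|/L$ over all $S\supseteq T$, up to additive error $j/L$. The marginal values of this objective lie in $[-2,2]$. Hence $t$ steps of the projected subgradient method on its Lov\'asz extension give a set with error $O(m/\sqrt t)$; see \cite{bach}. Each step evaluates $f$ on a chain, which takes two greedy runs. The total cost is $O(m+m^3L^2/j^2)$.

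Comparing $U_+$ with $T$ gives $|U_+|\le3jL$. Comparing it with its supersets gives
\begin{equation}\label{eq:prune}
f(U_+\cup S)-f(U_+)\ge-\frac{|S|+j}{L}\qquad\text{for every }S\subseteq E.
\end{equation}
Find $U_-$ in the same way with the matroids interchanged, and let $U=U_+\cup U_-$. We will only use prices satisfying
\begin{equation}\label{eq:box}
q\le0\text{ outside }U_+,\qquad q\ge0\text{ outside }U_-.
\end{equation}
In particular, both $q$ and $w-q$ vanish outside $U$.

\begin{lem}[A small minor]\label{lem:minor}
Using $O(m)$ queries, we can find $E'\supseteq U$ with $|E'|=O(jL)$ such that the following holds for $C=B\setminus E'$ and $M_i'=(M_i/C)|E'$. If $x$ vanishes outside $U$ and $B'$ is an $x$-maximum basis of $M_i'$, then $B'\cup C$ is an $x$-maximum basis of $M_i$.
\end{lem}
\begin{proof}
Let $B_i^+$ and $B_i^-$ be the greedy bases of $M_i$ for $\ind_U$ and $-\ind_U$, with ties favoring $B$. By (F2), each differs from $B$ by at most $|U|$ exchanges. Let $E'$ be the union of $U$ and the four sets $B\triangle B_i^\pm$.

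The basis $B_i^+$ contains $C$ and a basis of $U$, and $C$ is disjoint from $U$. So every $S\subseteq U$ has the same rank in $M_i'$ as in $M_i$. The set $B_i^-\setminus U$ spans $E\setminus U$ and lies in $C\cup E'$. So every $S\supseteq E\setminus U$ satisfies $\rk_{M_i}(S)=\rk_{M_i'}(S\cap E')+|C|$. Each upper set of $x$ is of one of these two kinds, and the lemma follows from (F1).
\end{proof}

\begin{lem}[Solving the restricted problem]\label{lem:box}
Using $\hO(j^2L)$ further queries, we can find $q$ satisfying \eqref{eq:box} and a pair certified by $q$, with difference $g$, such that every element $u$ satisfies
\begin{equation}\label{eq:kkt}
g(u)=1\ \Rightarrow\ u\notin U_-\text{ and }q(u)=0,\qquad g(u)=-1\ \Rightarrow\ u\notin U_+\text{ and }q(u)=0.
\end{equation}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:minor}, we can work in $(M_1',M_2')$, which has the common basis $B\cap E'$. Start with $q=0$ and $B_1=B\cap E'$. Let $B_2$ be the greedy basis for $w$, with ties favoring $B_1$. By (F2), at most $2j$ elements violate \eqref{eq:kkt}. Let $u$ be one of them. By symmetry, assume that $g(u)=1$. Compute the distances $d$ from $u$, and let
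\[
D=\min\bigl(\{d(v):g(v)=-1\}\cup\{d(v)+q(v):v\notin U_-\}\bigr).
\]
As in the proof of Proposition~\ref{prop:aug} with $b=0$, some element with $g(v)=-1$ is reachable. So $D$ is finite. Apply Lemma~\ref{lem:push} to an element $v$ attaining the minimum, where possibly $v=u$.

Prices only decrease, and the choice of $D$ keeps them nonnegative outside $U_-$. So \eqref{eq:box} is preserved. Elements with $g=-1$ have $d\ge D$, and elements with $g=1$ have no incoming arcs. Hence every element other than $u$ with $g\ne0$ keeps its price. After the move, $v$ either has difference zero, or lies outside $U_-$ and has difference one and price zero. If $v\ne u$, then $u$ has difference zero. Thus the number of violations decreases. Each of the at most $2j$ iterations costs $\hO(jL)$ queries.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Take $q$ and $g$ from Lemma~\ref{lem:box}, and fix $S\subseteq E$. Let $S_0=\{u\in S\setminus U_+:q(u)=0\}$ and $S_1=S\setminus S_0$. Let $\mu>0$ be small and $N$ be large. By \eqref{eq:kkt}, we have $g(S_1)\ge0$. So \eqref{eq:dual} gives $F_w(q+\mu\ind_{S_1})\ge F_w(q)$.

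By \eqref{eq:box}, we have $q+\mu\ind_{S_1}\le N\ind_{U_+}$, with equality on $S_0$. Lemma~\ref{lem:mono} with $\eta=0$ now gives
\begin{align*}
F_w(q+\mu\ind_S)-F_w(q)
&\ge F_w(q+\mu\ind_{S_1}+\mu\ind_{S_0})-F_w(q+\mu\ind_{S_1})\\
&\ge F_w(N\ind_{U_+}+\mu\ind_{S_0})-F_w(N\ind_{U_+})\\
&=\mu\bigl(f(U_+\cup S_0)-f(U_+)\bigr)\ \ge\ -\mu\,\frac{|S|+j}{L}.
\end{align*}
The equality follows from the Greedy algorithm, since $w$ vanishes outside $U_+$. The last inequality is \eqref{eq:prune}.

For small $\mu$, a pair certified by $q+\mu\ind_S$ is also certified by $q$. If its difference is $g'$, the left side above equals $\mu g'(S)$. So $g'(E\setminus S)=-g'(S)\le(|S|+j)/L$. By symmetry, some pair certified by $q$ has a difference $g''$ with $g''(S)\le(|S|+j)/L$. These two bounds hold for every $S$, and together they prove the proposition.
\end{proof}

\section{Analysis of the number of queries}\label{sec:analysis}

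Call an invocation of \textsc{Solve} \emph{internal} if it continues past step 2.

\begin{lem}[Number of calls]\label{lem:calls}
There are $\tO(n/j)$ internal calls.
\end{lem}
\begin{proof}
Consider an internal call. Let $\cP_i'$ consist of the classes passed to its recursive calls for the $i$th matroid, together with the singletons of $Z$. This partition refines $\cP_i$. Define $a_i=[y_i]_{10n\eta}$ on each of $E_1,E_2$, and define $a_1=c$ and $a_2=0$ on $Z$. Then $a_i$ is constant on each class of $\cP_i'$, and
\[
\|c-a_1-a_2\|\le\eta+20n^2\eta<\Delta/n.
\]
In each class of $\cP_i$, choose a largest class of $\cP_i'$. Let $\alpha_i$ extend the value of $a_i$ on the chosen class to the whole class of $\cP_i$. Let $Y$ be the set of elements that lie outside the chosen class for at least one $i$. The vector $c-\alpha_1-\alpha_2$ is equivalent to $w$, and its entries outside $Y$ have absolute value below $\Delta/n$. By Lemma~\ref{lem:rewrite}, $|Y|=\Omega(j/\log^2n)$.

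For each element of $Y$, one of its two classes shrinks by at least half. This happens $O(\log n)$ times per element over the entire recursion. Hence there are $O(n\log^3n/j)$ internal calls.
\end{proof}

\begin{lem}[Number of repairs]\label{lem:repairs}
The final values $v_t$ of step 4 sum to $\tO(n/L)$ over all internal calls.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:deficit}, every pair of $\Phi^t$ has a difference $g$ with $g(R_t)\ge v_t$. Every pair certified by $q$ for the weights $\bar c$ is a pair of $\Phi^t$. So Proposition~\ref{prop:sparse} gives
\[
v_t\le\frac{\min\{|R_t|,|E\setminus R_t|\}+j}{L}.
\]
An element on the smaller side either leaves the recursion or passes to a subproblem of at most half the size. The minima therefore sum to $O(n\log n)$. By Lemma~\ref{lem:calls}, the terms $j$ sum to $\tO(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $r\le n^{8/9}$. The prices $p=0$ certify a greedy pair, whose deficit is at most $r$. Proposition~\ref{prop:aug} then solves the problem with $\hO(nr)$ queries.

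Otherwise, run \textsc{Solve}. It terminates by Lemma~\ref{lem:calls}, and it is correct by Lemma~\ref{lem:correct}. Apart from recursion, steps 3--6 of an internal call cost
\[
\hO\bigl(n^{5/3}+j^2L+n^3L^2/j^2\bigr)=\hO(n^{5/3})
\]
queries. Step 7 costs $\hO(nv_t)$ queries, because $\|g_t-g_{t-1}\|_1+\|g_{t-1}\|_1\le10v_t$. The calls that end in step 2 have disjoint ground sets, so they cost $\hO(nj)$ in total. By Lemmas~\ref{lem:calls} and~\ref{lem:repairs}, the overall number of queries is
\[
\hO\Bigl(\frac nj\cdot n^{5/3}+\frac nL\cdot n+nj\Bigr)=\hO(n^{17/9}).
\]

There are polynomially many randomized steps, so all of them succeed with high probability. Every step also uses polynomially many arithmetic operations. We abort a run that exceeds its query or operation budget. At the end of a run, we check the output and its certifying prices using $O(n)$ queries, and we restart after an abort or a failed check. The answer is then always correct, and the expected number of runs is constant. Rescaling $\kappa$ completes the proof.
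\end{proof}

\end{document}
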